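\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\phi}{\varphi}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{The sparsest vertex-critical graphs without small critical edge sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A \emph{$(k,r)$-graph} is a graph of chromatic number $k$ that becomes $(k-1)$-colorable when any vertex is deleted, but not when at most $r$ edges are deleted. The study of these graphs goes back to Dirac (1970) and Erd\H{o}s (1985). Every $(k,r)$-graph has minimum degree at least $(k-1)(r+1)$. Skottova and Steiner asked whether this bound can be met at all vertices in the smallest case, that is, whether there is a $6$-regular $(4,1)$-graph.

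We prove that it can be met in every case: for all $k\ge4$ and $r\ge1$ there are infinitely many $(k-1)(r+1)$-regular $(k,r)$-graphs. This contrasts with the case $r=0$, where Brooks' theorem leaves only the complete graph. We also show that the minimum number of edges of a $(k,r)$-graph of order $n$ is
$$\tfrac12(k-1)(r+1)\,n+O(1).$$
Finally, the regular examples can be given arbitrarily large girth once $r\ge200\log k$, and this condition is optimal up to the constant factor. The proofs pack $r+1$ copies of an almost bipartite critical graph in such a way that the copies can be recolored independently, and then replace the vertices by the color classes of sparse uniquely colorable graphs.
\end{abstract}

\maketitle

\section{Introduction}

A graph $G$ with $\chi(G)=k$ is \emph{$k$-vertex-critical} if $\chi(G-v)<k$ for all vertices $v$. Such graphs are the minimal obstructions to $(k-1)$-colorability, and how sparse they can be is one of the oldest questions about them. Their minimum degree is at least $k-1$, and by Brooks' theorem the only $(k-1)$-regular example for $k\ge4$ is $K_k$. A long line of work, starting with Dirac and Gallai, led to the theorem of Kostochka and Yancey~\cite{KY} that large $k$-vertex-critical graphs have average degree at least $k-\frac2{k-1}-o(1)$.

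Another classical question is how far criticality of the vertices is from criticality of the edges. A set $R\subseteq E(G)$ is \emph{critical} if $\chi(G-R)<\chi(G)$. A \emph{$(k,r)$-graph} is a $k$-vertex-critical graph with no critical set of at most $r$ edges. Dirac conjectured in 1970 that $(k,1)$-graphs exist for all $k\ge4$, and Erd\H{o}s~\cite{erdos} asked the same for every $r$. Brown~\cite{brown} found a $(5,1)$-graph, Lattanzio~\cite{lattanzio} found $(k,1)$-graphs whenever $k-1$ is composite, and Jensen~\cite{jensen} found them for all $k\ge5$. Martinsson and Steiner~\cite{MS} obtained $(k,r)$-graphs when $k$ is large in terms of $r$, and Skottova and Steiner~\cite{SS} obtained them for all $k\ge5$ and $r\ge1$.

This paper determines how sparse a $(k,r)$-graph can be. Let $v$ be a vertex of a $(k,r)$-graph $G$ and take a proper $(k-1)$-coloring of $G-v$. For each color, the edges from $v$ to that color form a critical set. Hence
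\begin{equation}\label{eq:lower}
\delta(G)\ge(k-1)(r+1).
\end{equation}
The circulant graphs of~\cite{SS} are far from this bound: their degree exceeds $84r$ for $k=5$, and is at least quadratic in $r$ for $k\ge7$. Skottova and Steiner proved that every $(4,r)$-graph is even $(3r+3)$-edge-connected, and ended their paper with the following question.

\begin{problem}[{\cite[Problem 5.2]{SS}}]\label{prob}
Is there a $(4,1)$-graph in which all vertices have degree $6$?
\end{problem}

Ferudun~\cite{ferudun} showed that such a graph would have at least $16$ vertices, and restricted its $6$-edge-cuts.

\medskip
\paragraph*{\textbf{Our results.}}
We answer Problem~\ref{prob} affirmatively, together with its analogue for all other parameters. Thus Brooks' theorem has no counterpart for any $r\ge1$.

\begin{theorem}\label{thm:regular}
Let $k\ge4$ and $r\ge1$. For all $n$ in some infinite arithmetic progression, there is a $(k-1)(r+1)$-regular $(k,r)$-graph of order $n$.
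\end{theorem}

So a $(k,r)$-graph of maximum degree at most $\Delta$ exists if and only if $\Delta\ge(k-1)(r+1)$, and the edge-connectivity bound of~\cite{SS} is sharp for every $r$. The theorem includes the case $k=4$ of the existence questions of Dirac and Erd\H{o}s, which is recorded as open in~\cite{SS}. Our concern here is the exact degree, and the proof uses no earlier construction of $(k,r)$-graphs.

The same construction gives the extremal number of edges for every large order, up to an additive constant. Unlike for $r=0$, the trivial bound has the correct linear term.

\begin{theorem}\label{thm:edges}
Fix $k\ge4$ and $r\ge1$. For large $n$, the minimum number of edges of a $(k,r)$-graph of order $n$ is
$$\tfrac12(k-1)(r+1)\,n+O(1).$$
\end{theorem}

The extremal graphs can also be sparse in the local sense.

\begin{theorem}\label{thm:girth}
Let $k\ge4$, $r\ge200\log k$ and $g\ge3$. There are infinitely many $(k-1)(r+1)$-regular $(k,r)$-graphs of girth at least $g$.
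\end{theorem}

A $(k,r+1)$-graph is also a $(k,r)$-graph, so $(k,r)$-graphs of arbitrarily large girth exist for all $k\ge4$ and $r\ge1$. The logarithm in Theorem~\ref{thm:girth} is necessary. Molloy~\cite{molloy} proved that triangle-free graphs of maximum degree $\Delta$ have chromatic number at most $(1+o(1))\Delta/\log\Delta$. Hence a triangle-free $(k-1)(r+1)$-regular $(k,r)$-graph has $r\ge(1-o(1))\log k$ as $k\to\infty$.

All three theorems are deduced from the following packing result, in which $q$ stands for $k-1$ and $s$ for $r+1$. Here and below, colorings use the color set $\Z_q$ and need not be proper. The essential properties are (H1) and (H2). They say that $H$ consists of $s$ obstructions to $q$-colorability that do not interfere with each other.

\begin{theorem}\label{thm:packing}
For every $q\ge3$ there are positive integers $\alpha,\beta,D$ such that the following holds for all $s\ge2$, $m\ge1$, $g\ge3$ and all sufficiently large $N$. There is a graph $H$ whose vertex set is partitioned into independent sets, called \emph{blocks}, and whose edge set is partitioned into sets $E_1,\dots,E_s$ of size $\alpha N+\beta$. One block is a singleton $\{w\}$, all others have size $q$, and the following hold.
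\begin{enumerate}[label=\textup{(H\arabic*)}]
\item Every coloring of $H$ has a monochromatic edge in each $E_i$.
\item For all $e_1\in E_1,\dots,e_s\in E_s$, the graph $H-\{e_1,\dots,e_s\}$ has a proper coloring that is injective on every block.
\item The vertex $w$ lies on $q$ edges of each $E_i$. For every other block $B$ there are integers $m_B\in[m,2m]$ and $\delta_B\in[1,D]$ such that, for all $u\in B$ and all $i$, the edges of $E_i$ at $u$ are partitioned into $m_B$ sets of size $\delta_B$, called \emph{fans} at $u$.
\item Contract each block to a vertex. Then every closed trail of length at most $g$ that visits $w$ at most once enters and leaves some block $B\neq\{w\}$ by two consecutive edges that belong to one fan at a vertex of $B$.
\end{enumerate}
\end{theorem}

\paragraph*{\textbf{Notation.}}
Graphs are simple unless called multigraphs, and two parallel edges of a multigraph count as a cycle. Logarithms are natural. A \emph{row} is a tuple of $q$ distinct vertices indexed by $\Z_q$. Under a given coloring, a set of vertices is \emph{rainbow} if its colors are distinct and \emph{constant} if they are all equal. A coloring of $H$ is \emph{admissible} if all blocks are rainbow.

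\medskip
\paragraph*{\textbf{Organization.}}
Section~\ref{sec:deduce} deduces Theorems~\ref{thm:regular} and~\ref{thm:edges} from Theorem~\ref{thm:packing}, and Section~\ref{sec:girth} does the same for Theorem~\ref{thm:girth}. The main work is in Section~\ref{sec:main}, where Theorem~\ref{thm:packing} is proved. That proof needs one gadget of bounded size, which is constructed in Appendix~\ref{sec:fork}. Section~\ref{sec:conc} lists some open questions.

\section{Proof of Theorems~\ref{thm:regular} and~\ref{thm:edges}, assuming Theorem~\ref{thm:packing}}\label{sec:deduce}

Put $q=k-1\ge3$ and $s=r+1\ge2$. We lower the degrees of $H$ by splitting its vertices, and force the copies of a vertex to keep a common color. This is a familiar device in hardness reductions~\cite{GJS,PY}. Here we cannot afford any auxiliary vertex or spare edge, so the $q$ vertices of a block are split together and hold each other in place.

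\begin{definition}
A \emph{rigid graph of width $M$} is a $q$-partite graph with parts of size $M$ such that
\begin{itemize}
\item every vertex has exactly $s$ neighbors in each other part, and
\item every coloring with fewer than $s$ monochromatic edges is constant on each part and gives different parts different colors.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:rigid}
For every $M\ge4s^2$ there is a rigid graph of width $M$ in which some two vertices of the same part have no common neighbor.
\end{lemma}

\begin{proof}
The vertex set is $\Z_{qM}$. For $0\le a<q$, the vertex $qx+a$ lies in part $a$ and has \emph{position} $x\in\Z_M$. Put $t=\lfloor s/2\rfloor\ge1$. If $s$ is even, join two vertices of different parts when their cyclic distance is less than $qt$. If $s$ is odd, join them when their positions have cyclic distance at most $t$. In each other part, a vertex then has $t$ neighbors on either side, and for odd $s$ one further neighbor in its own position. The vertices $0$ and $2qs$ have no common neighbor.

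Take a coloring with at most $s-1$ monochromatic edges. Their ends occupy at most $2s-2$ positions, so some $2s$ consecutive positions contain none of these ends. For even $s$, any $q$ consecutive vertices form a clique. For odd $s$, each position is a clique, and each vertex is adjacent to all vertices of the previous position outside its own part. In both cases we may therefore rename the colors so that, in these $2s$ positions, every vertex of part $a$ has color $a$.

Call a vertex \emph{wrong} if its color differs from its part, and suppose that there is a wrong vertex. Cut the cycle open at the $2s$ positions just found. If a wrong vertex $v$ has color $b$, then each neighbor of $v$ in part $b$ that is not wrong gives a monochromatic edge whose only wrong end is $v$.

For even $s$, the first wrong vertex has $t$ such edges going backwards and the last has $t$ going forwards, giving $s$ in total. For odd $s$, consider the first and the last position containing a wrong vertex. The last gives $t$ such edges going forwards. If the first contains at least two wrong vertices, it gives $2t\ge t+1$ edges going backwards. If it contains only one, it gives $t$ edges going backwards and one inside the position. In all cases there are at least $s$ monochromatic edges, a contradiction.
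\end{proof}

Let $H$ be as in Theorem~\ref{thm:packing}. An \emph{expansion} of $H$ is a graph $G$ obtained as follows. Keep $w$, and replace every other block $B$ by a rigid graph $R_B$ of width $m_B\delta_B$, with parts $V_u$ for $u\in B$. For each $u\ne w$ and each $i$, choose a bijection from the edges of $E_i$ at $u$ to $V_u$, and move the end $u$ of each of these edges to its image. Since $H$ is simple and its blocks are independent, $G$ is simple.

\begin{lemma}\label{lem:expand}
Every expansion $G$ of $H$ is a $qs$-regular $(k,r)$-graph of order $2(\alpha N+\beta)-q+1$.
\end{lemma}

\begin{proof}
The vertex $w$ lies on $q$ edges of each $E_i$. Every other vertex lies on one edge of each $E_i$ and on $(q-1)s$ edges of a rigid graph. This gives the degree, and counting the ends of the edges in $E_1$ gives the order.

Suppose that a coloring of $G$ has fewer than $s$ monochromatic edges. By rigidity it is constant on every $V_u$. It therefore defines a coloring of $H$ with fewer than $s$ monochromatic edges, contrary to (H1). So $G-R$ has no proper $q$-coloring when $|R|\le r$.

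Given $v\in V(G)$, choose an edge $e_i\in E_i$ at $v$ for every $i$. Take the coloring from (H2) and give all of $V_u$ the color of $u$. The rigid graphs are properly colored because the blocks are rainbow. Hence all monochromatic edges contain $v$, and $\chi(G-v)\le q$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:regular} and~\ref{thm:edges}]
Apply Theorem~\ref{thm:packing} with $m=4s^2$, and expand using the graphs of Lemma~\ref{lem:rigid}. Lemma~\ref{lem:expand} gives Theorem~\ref{thm:regular}.

The lower bound in Theorem~\ref{thm:edges} follows from~\eqref{eq:lower}. For the upper bound let $n$ be large, and take such an expansion $G$ of order $n+j$ with $0\le j<2\alpha$. The rigid graphs in $G$ have bounded order, so there are at least $j$ of them. In each of $j$ rigid graphs, identify two vertices of the same part with no common neighbor. No loops or parallel edges arise, as $H$ is simple.

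A coloring of the new graph pulls back to $G$, so it has at least $s$ monochromatic edges. The colorings in the last paragraph of the proof of Lemma~\ref{lem:expand} are constant on parts, so they show that deleting any vertex still leaves a $q$-colorable graph. We have obtained a $(k,r)$-graph with $n$ vertices and $qs(n+j)/2$ edges.
\end{proof}

\section{Proof of Theorem~\ref{thm:girth}, assuming Theorem~\ref{thm:packing}}\label{sec:girth}

The main point is to find rigid graphs of large girth. Like Bollob\'as and Sauer~\cite{BS} in their work on uniquely colorable graphs, we use random multipartite graphs. Two known facts are needed.
\begin{itemize}
\item In a random $M$-fold lift of a fixed connected loopless multigraph of minimum degree at least $3$, the numbers of cycles of lengths $2,\dots,g$ converge to independent Poisson variables as $M\to\infty$ (see~\cite{GJR}).
\item If $\sigma$ is a uniformly random permutation, $a_{ij}\in[0,1]$, and $X=\sum_ia_{i\sigma(i)}$ has mean $\nu$, then $\mathbb P(|X-\nu|\ge\lambda)\le2\exp(-\lambda^2/(4\nu+2\lambda))$ for all $\lambda>0$ (Chatterjee~\cite[Proposition 1.1]{chatterjee}).
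\end{itemize}

\begin{lemma}\label{lem:random}
Let $q\ge3$, $s\ge200\log q$ and $g\ge3$. For all sufficiently large $M$ there is a rigid graph of width $M$ and girth at least $g$.
\end{lemma}

\begin{proof}
Take $q$ parts of size $M$ and put $s$ uniformly random perfect matchings between every two parts, all independently. This is a random lift of $K_q$ with $s$-fold edges, so its girth is at least $g$ with probability bounded away from zero. It suffices to prove that the coloring condition of rigidity holds with probability $1-o(1)$.

For a coloring $\phi$, choose a most frequent color in each part and call it the \emph{main color} of the part. Let $T(\phi)$ be the set of vertices that do not have the main color of their part. Put $\varepsilon=q^{-10}$.

\smallskip\noindent\emph{Large sets.}
Fix $\phi$ with $t=|T(\phi)|\ge\varepsilon M$. Let $n_{ac}$ count the vertices of color $c$ in part $a$. By convexity, the expected number of monochromatic edges is
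$$\frac{s}{2M}\Big(\sum_c\Big(\sum_an_{ac}\Big)^2-\sum_{a,c}n_{ac}^2\Big)\ge\frac s{2M}\Big(qM^2-M\sum_a\max_cn_{ac}\Big)=\frac{st}2 .$$
Suppose that one matching contributes $X$ monochromatic edges, with mean $\nu$. Then $\mathbb P(X<s)\le2e^{s/3-\nu/6}$. This is trivial for $\nu\le s$, and otherwise follows from Chatterjee's inequality with $\lambda=\nu-s$. By independence, $\phi$ has fewer than $s$ monochromatic edges with probability $O(e^{-st/12})=O(q^{-16t})$. The number of colorings with this value of $t$ is at most
$$q^q\binom{qM}tq^t\le q^q(eq^2/\varepsilon)^t\le q^{q+13t}.$$
So with probability $1-o(1)$, every $\phi$ with $|T(\phi)|\ge\varepsilon M$ has at least $s$ monochromatic edges.

\smallskip\noindent\emph{Small sets.}
Fix a set $T$ of $t$ vertices, where $2\le t\le\varepsilon M$, and reveal the edges at its vertices one at a time. There are at most $qst$ steps. In each step, the other end of the edge lies in $T$ with conditional probability at most $2t/M$. So, with $j=\lceil st/4\rceil$, the probability that $T$ spans at least $j$ edges is at most
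$$\binom{qst}{j}\Big(\frac{2t}M\Big)^j\le\Big(\frac{8eqt}M\Big)^j\le\Big(\frac tM\Big)^{st/8},$$
where we used $8eq\le q^5\le(M/t)^{1/2}$. There are at most $(eqM/t)^t\le(M/t)^{2t}$ such sets, and $\sum_{2\le t\le\varepsilon M}(t/M)^t=o(1)$. So with probability $1-o(1)$, every such $T$ spans fewer than $s|T|/4$ edges.

\smallskip
Assume both conclusions, and let $\phi$ have fewer than $s$ monochromatic edges. Then $T=T(\phi)$ has size $t<\varepsilon M$. The main colors are distinct, since otherwise at least $s(M-t)$ edges would be monochromatic. Each $v\in T$ thus has $s$ edges to the part with main color $\phi(v)$, and those that leave $T$ are monochromatic. This excludes $t=1$. For $t\ge2$ it shows that $T$ spans at least $(st-s+1)/2\ge st/4$ edges, which is also excluded. Hence $T$ is empty.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:girth}]
Choose $m>(qs)^g$ so large that Lemma~\ref{lem:random} applies to all $M\ge m$. Take $H$ from Theorem~\ref{thm:packing}, and let each $R_B$ have girth at least $g$.

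For $u\in B$, consider the graph on $V_u$ in which two vertices are adjacent if their distance in $R_B$ is less than $g$. Its maximum degree is less than $m_B$. By the Hajnal--Szemer\'edi theorem~\cite{HS}, it has a proper coloring with $m_B$ classes of equal size $\delta_B$. Choose the bijections in the expansion so that each fan at $u$ is mapped onto one of these classes.

Suppose that the expansion has a cycle of length less than $g$. It does not lie inside any $R_B$, so its edges from $H$ form a closed trail as in (H4). The cycle therefore contains a path in some $R_B$ between two different vertices of one class. Such a path has length at least $g$, a contradiction. Lemma~\ref{lem:expand} completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:packing}}\label{sec:main}

Throughout this section $q,s,m,g$ are fixed and $N$ is large. Implied constants do not depend on $N$.

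\medskip
\paragraph*{\textbf{Motivation and overview of the proof.}}
We first build a graph $C$ with no proper $q$-coloring by arranging bounded gadgets along a binary tree. Apart from a bounded portion, $C$ is bipartite and has a default coloring in which each vertex sees only one color. For every edge $e$, the graph $C-e$ has a proper coloring that departs from the default only along a path of $O(\log N)$ gadgets. The graph $H$ is the union of $s$ copies of $C$, glued so that every cycle created by the gluing has length $\Omega(\log N)$.

To prove (H2), we have to use $s$ of these colorings at the same time. Recoloring a vertex for the sake of one copy disturbs the other copies, but this can be repaired locally with a third color, much as in Albertson's theorem on distant precolored vertices~\cite{albertson}. The difficulty is that the $s$ paths may come close to each other or to themselves. Since their length is within a constant factor of the girth, this happens only a bounded number of times. The resulting constraints form a forest, and we satisfy them one by one by permuting colors.

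\medskip
\paragraph*{\textbf{The graph $C$.}}
The following lemma is proved in Appendix~\ref{sec:fork}.

\begin{lemma}[Fork]\label{lem:fork}
There is a bipartite graph $F$ without isolated vertices that has three disjoint rows, one \emph{input} and two \emph{outputs}, with the following properties. Each row lies in one side of the bipartition, there are no edges between the rows, and:
\begin{enumerate}[label=\textup{(F\arabic*)}]
\item A coloring of the rows extends to a proper coloring of $F$ if and only if the input is not rainbow or some output is rainbow.
\item For every edge $e$, the graph $F-e$ has a proper coloring in which the input is rainbow and no output is rainbow.
\item All vertices of the three rows have degree $q-1$.
\end{enumerate}
\end{lemma}

A \emph{fork} is a copy of $F$. A \emph{cap} is a star with $q$ leaves; its leaves form its input, and it has no outputs. Caps also satisfy (F1) and (F2). A \emph{unit} is a fork or a cap, and its \emph{interior} is the set of its vertices outside its rows. To make one unit a \emph{child} of another, we identify its input with an unused output of the latter.

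A \emph{branch} consists of $N$ forks arranged in this way along a fixed binary tree of depth $O(\log N)$, with a cap on each of the $N+1$ remaining outputs. A branch is bipartite, and each of its rows lies in one side.

To form $C$, arrange $q(q-1)$ forks along a binary tree, which leaves $q(q-1)+1$ unused outputs. Put a cap, with center $z$, on one of them. These forks and this cap form the \emph{trunk}. On the other outputs put isomorphic branches $\Lambda_{ab}$, one for each ordered pair of distinct colors $a,b$. Finally, turn the input of the root fork into a clique, the \emph{root clique}.

Then $|E(C)|=\alpha N+\beta$, where $\alpha$, $\beta$ and the maximum degree $D$ of $C$ depend only on $q$. The graph $C$ has no proper coloring. Indeed, the root clique would be rainbow, and by (F1) we could follow rainbow rows down to a cap, whose center would see all colors.

Next we give every vertex a \emph{label}. In $\Lambda_{ab}$, the side containing the top input gets the label $(a,b)$ and the other side gets $(b,a)$. The vertices outside the branches are $z$, the interiors of $q(q-1)$ forks, and some whole rows. By (F3), the vertices of any one row all have degree $2q-2$ in $C$, or all have degree $q$. So, apart from $z$, each degree is taken by a multiple of $q$ of these remaining vertices. We distribute the vertices of each degree equally among the labels $(a,a+1)$, $a\in\Z_q$, and give $z$ the label $(0,1)$.

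A vertex of degree $\delta$ and label $(a,b)$ has \emph{type} $(\delta,a,b)$. The branch vertices of this type lie in $\Lambda_{ab}$ and $\Lambda_{ba}$, and their number equals the number of vertices of one branch that have degree $\delta$ in $C$. Consequently:
\begin{itemize}
\item every type that occurs in $C$ occurs at least $N$ times in $C-z$, and
\item the types $(\delta,a+j,b+j)$, $j\in\Z_q$, occur equally often in $C-z$.
\end{itemize}

\paragraph*{\textbf{The graph $H$.}}
By these two facts, we can partition $V(C)\setminus\{z\}$ into \emph{bundles}, and the bundles into \emph{blocks}, as follows. A bundle consists of between $m$ and $2m$ vertices of one type. A block consists of $q$ bundles of equal size whose types are $(\delta,a+j,b+j)$, $j\in\Z_q$, for some $\delta,a,b$. Let $w=\{z\}$ be one more bundle, forming a block by itself. The bundles are the vertices of $H$, and each inherits the type and label of its members.

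Let $C_1,\dots,C_s$ be disjoint copies of $C$. A \emph{placement} is a type-preserving map $\pi\colon\bigcup_iV(C_i)\to V(H)$ that sends exactly $|u|$ vertices of each $C_i$ to each bundle $u$. Placements clearly exist. Given one, let
$$E_i=\{\pi(x)\pi(y):xy\in E(C_i)\}.$$

We choose the placement with the help of an auxiliary multigraph $I$. Call the rows and the interiors of the units of $C_1,\dots,C_s$ \emph{pieces}. The nodes of $I$ are the pieces and the blocks. Each interior is joined to the rows of its unit by \emph{tree edges}, and these form $s$ trees. For each vertex $x$ of each $C_i$ there is also an edge, the \emph{link} of $x$, between the piece containing $x$ and the block containing $\pi(x)$. The maximum degree of $I$ is at most some constant $\Delta\ge2$.

The next lemma adapts the switching argument of Erd\H{o}s and Sachs~\cite{ES}.

\begin{lemma}\label{lem:switch}
There is a placement for which $I$ has girth $\Omega(\log N)$.
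\end{lemma}

\begin{proof}
Choose $\pi$ so that the girth $\gamma$ of $I$ is largest and, subject to this, the number of cycles of length $\gamma$ is smallest. Suppose that $2\Delta^{\gamma+2}<N$. A shortest cycle contains the link $PB$ of some $x\in V(C_i)$. At most $2\Delta^{\gamma+2}$ links have an end within distance $\gamma$ of $\{P,B\}$. So some $x'\in V(C_i)$ of the same type as $x$ has a link $P'B'$ with no such end. Exchange $\pi(x)$ and $\pi(x')$, which replaces these two links by $PB'$ and $P'B$.

Suppose that a cycle of length at most $\gamma$ uses a new link. It cannot contain a path of old edges from $\{P,B\}$ to $\{P',B'\}$. It therefore consists of both new links, a $P$--$B$ path and a $P'$--$B'$ path. Each of these paths formed a cycle with one of the removed links, so the total length is at least $2\gamma$, which is absurd. Thus the exchange destroys a cycle of length $\gamma$ and creates none of length at most $\gamma$, contrary to the choice of $\pi$.
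\end{proof}

Fix such a placement. As $N$ is large,
\begin{equation}\label{eq:once}
\text{no closed walk in $I$ of length at most $11$ traverses a link exactly once.}
\end{equation}
The ends of an edge $xy$ of some $C_i$ lie in equal or adjacent pieces. The \emph{track} of $xy$ is the walk in $I$ formed by the link of $x$, at most one tree edge, and the link of $y$. Applying~\eqref{eq:once} to one track shows that $\pi(x)$ and $\pi(y)$ lie in different blocks. Applying it to two tracks shows that no two edges join the same two blocks. Hence $H$ is simple, its blocks are independent, and $\pi$ maps the edges of $C_1,\dots,C_s$ bijectively to those of $H$. From now on we identify these edges.

\begin{proof}[Proof of \textup{(H1)}, \textup{(H3)} and \textup{(H4)}]
A coloring of $H$ pulls back to a coloring of each $C_i$, which gives (H1). For (H3), the fans at $u\ne w$ are the sets of edges at the vertices $x\in\pi^{-1}(u)$.

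For (H4), let $x_1y_1,\dots,x_\ell y_\ell$ be the edges of the trail, in order and oriented along it. Their tracks form a closed walk in $I$. This walk reverses along an edge only where $y_j=x_{j+1}$, with indices read cyclically. If this happens with $\pi(y_j)\ne w$, we have two consecutive edges of one fan, as required. It happens at most once with $\pi(y_j)=w$. In that case $x_j\ne y_{j+1}$, and we replace the two tracks concerned by the link of $x_j$, the path of tree edges to the piece containing $y_{j+1}$, and the link of $y_{j+1}$. We are left with a closed walk of length at most $3g$ that never reverses. It contains a cycle, contrary to Lemma~\ref{lem:switch}.
\end{proof}

\begin{proof}[Proof of \textup{(H2)}]
Fix $e_i\in E(C_i)$ for $1\le i\le s$. A unit containing one of these edges is a \emph{target}. A unit is \emph{active} if it lies in a trunk, or is a target, an ancestor of a target or a child of a target. There are $O(\log N)$ active units, and the parent of an active unit is active.

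\begin{claim}\label{cl:psi}
The graph $\bigcup_i(C_i-e_i)$ has a proper coloring $\psi$ in which the input of every inactive unit is constant.
\end{claim}

\begin{proof}
We treat each $C_i$ separately. If $e_i$ lies in the root clique, color this clique so that only the ends of $e_i$ agree. Otherwise color the target by (F2), and make the inputs of its ancestors rainbow. In both cases make all remaining rows constant. By (F1), the coloring extends to all remaining interiors.
\end{proof}

Let $A$ be the set of interiors and inputs of active units. It induces a forest with $s$ components in $I$. A \emph{boundary row} is an output of an active unit that is not in $A$; it is the input of an inactive unit. A \emph{seed} is a boundary row or a single vertex of a piece in $A$. The seeds partition the vertex set of the union of the active units. Each seed is constant under $\psi$, and its vertices have a common label.

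The seeds correspond bijectively to the edges of $I$ that leave $A$: a single vertex corresponds to its link, and a boundary row to the tree edge joining it to $A$. Let $W$ be the set of nodes outside $A$ within distance $6$ of $A$, and call the components of $I[W]$ \emph{clusters}. A seed $S$ is \emph{attached} to the cluster entered by its edge. All blocks meeting $\pi(S)$ belong to this cluster.

Let $H^-$ be the spanning subgraph of $H$ formed by the edges of inactive units. The tracks of these edges avoid $A$. Inactive units lie in branches, so the ends of each edge of $H^-$ have labels $(a,b)$ and $(b,a)$ for some $a,b$. Hence the \emph{default coloring}, which gives every vertex of $H$ the first entry of its label, is proper on $H^-$. It is also admissible.

A \emph{repair} of a cluster $K$ is an admissible proper coloring of $H^-$ that differs from the default only on blocks that belong to $K$ and lie within distance $5$ of $A$.

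\begin{claim}[Local Repair]\label{cl:repair}
If a seed $S$ is attached to $K$ and $c$ is any color, then some repair of $K$ gives color $c$ to all of $\pi(S)$.
\end{claim}

\begin{proof}
Let $(a,b)$ be the label of $S$, and let $P$ be the piece containing $S$. If $c\ne b$, put $Q=\pi(S)$. If $c=b$, let $Q$ consist of $\pi(S)$ and its neighbors in $H^-$. Let $Q'$ be the set of all other vertices in the blocks that meet $Q$.

For each $u\in Q$, choose a \emph{route} in $I$ from $P$ to the block of $u$ as follows. If $u=\pi(x)$ with $x\in S$, take the link of $x$. Otherwise take the link of a suitable $x\in S$, followed by the track of an edge of $H^-$ from $\pi(x)$ to $u$. Routes have length at most $4$, use only links of vertices in $\pi^{-1}(Q)$, and avoid $A$ after their first node. So every block meeting $Q$ lies in $K$ and within distance $5$ of $A$.

No block contains two vertices $u,u'$ of $Q$. Otherwise, name them so that $u\notin\pi(S)$ unless both lie in $\pi(S)$. Their routes form a closed walk that traverses the last link of the route of $u$ exactly once, contrary to~\eqref{eq:once}.

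Similarly, no edge of $H$ joins a vertex $u\in Q'$ to a vertex of $Q\cup Q'$. Its track and two routes would form a closed walk of length at most $11$, in which exactly one step is a link of a vertex in $\pi^{-1}(u)$.

Now color $\pi(S)$ with $c$, and color $Q\setminus\pi(S)$ with a color outside $\{a,b\}$. Make each block of size $q$ that meets $Q$ rainbow, so that no vertex of $Q'$ gets the second entry of its label. This is possible because these entries are distinct within a block, and $K_{q-1,q-1}$ minus a matching has a perfect matching when $q\ge3$. Use the default elsewhere.

It remains to check the edges of $H^-$. An edge with both ends in $Q\cup Q'$ has both ends in $Q$. By their labels, exactly one of them is in $\pi(S)$, so $c=b$ and their colors differ. An edge with exactly one end $u$ in $Q\cup Q'$ is monochromatic only if $u$ is colored with the second entry of its label. This requires $u\in\pi(S)$ and $c=b$, but then the other end would be in $Q$.
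\end{proof}

Repairs of different clusters can be combined: choose one repair for each cluster, use it on the blocks of that cluster, and use the default on all other blocks. Suppose that both ends of an edge of $H^-$ get non-default colors. Then its track lies in $W$, so their blocks belong to the same cluster. Thus every edge of $H^-$ is colored as in the default or as in a single repair, and the combined coloring is admissible and proper on $H^-$.

It therefore suffices to find a coloring $\theta$ of the active units and root cliques with no monochromatic edges other than $e_1,\dots,e_s$, together with a repair $\phi_K$ of every cluster $K$, such that
\begin{equation}\label{eq:agree}
\theta=\phi_K\circ\pi\quad\text{on every seed attached to }K.
\end{equation}
Let $\kappa(K)\ge1$ be the number of seeds attached to $K$, and call $K$ \emph{busy} if $\kappa(K)\ge2$.

\begin{claim}[Few Collisions]\label{cl:few}
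In total, the busy clusters have $O(1)$ nodes and $O(1)$ attached seeds.
\end{claim}

\begin{proof}
The graph $I[A\cup W]$ has $O(\log N)$ edges and girth $\Omega(\log N)$, so any family of edge-disjoint cycles in it has size $O(1)$. Erd\H{o}s and P\'osa~\cite{EP} proved that there is a function $f$ such that every graph with $v$ vertices and at least $v+f(t)$ edges has $t$ edge-disjoint cycles. So $I[A\cup W]$ has at most $|A|+|W|+O(1)$ edges. On the other hand, it has at least
$$(|A|-s)+\sum_K\big(|K|-1+\kappa(K)\big)=|A|+|W|-s+\sum_K(\kappa(K)-1)$$
edges. Hence $\sum_K(\kappa(K)-1)=O(1)$. The claim follows because $|K|\le\Delta^6\kappa(K)$.
\end{proof}

An active unit is \emph{quiet} if it is not a target and its interior has no neighbor in a busy cluster. By Claim~\ref{cl:few}, all but $O(1)$ active units are quiet. Delete the interiors of the quiet units from $I[A]$, and call the remaining components \emph{segments}. Let $J$ be the bipartite multigraph on the segments and the busy clusters that has one edge for each edge of $I$ between them. Its edges correspond exactly to the seeds attached to busy clusters.

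\begin{claim}\label{cl:forest}
The multigraph $J$ is a forest.
\end{claim}

\begin{proof}
Segments and clusters are connected, so a cycle in $J$ gives a cycle in $I$ through segments and busy clusters. This cycle contains $O(1)$ nodes of busy clusters and $O(1)$ interiors of active units. Its other nodes are rows, no two of which are adjacent. Thus it has bounded length, contrary to Lemma~\ref{lem:switch}.
\end{proof}

For a segment $\Sigma$, let $V(\Sigma)$ be the union of its pieces and of the boundary rows adjacent to it. These sets are pairwise disjoint unions of seeds. Each root clique, and each active unit that is not quiet, lies inside one of them. Call a coloring of $V(\Sigma)$ \emph{valid} if it has no monochromatic edges other than $e_1,\ldots,e_s$, and each row that is a node of $\Sigma$ is rainbow exactly when it is rainbow under $\psi$.

\begin{claim}[Extension]\label{cl:extend}
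Every coloring of a seed $S\subseteq V(\Sigma)$ extends to a valid coloring of $V(\Sigma)$ in which all other seeds are constant.
\end{claim}

\begin{proof}
If $S$ is a single vertex, permute the colors of $\psi$. Otherwise $S$ is an output of an active unit $U$. This unit is not a target, since the children of targets are active. So $\psi$ is proper on $U$ and constant on $S$. By (F1), the input of $U$ is not rainbow or its other output is rainbow. Hence, by (F1) again, we may change $\psi$ arbitrarily on $S$ and then recolor the interior of $U$.
\end{proof}

We now construct $\theta$ and the repairs in three steps.

First, root each component of $J$ at a segment, color that segment by $\psi$, and proceed away from the root. When a busy cluster $K$ is reached from a segment through a seed $S$, this seed is constant. We use Claim~\ref{cl:repair} to choose $\phi_K$ so that~\eqref{eq:agree} holds on $S$. When a segment is reached from a cluster $K$ through a seed $S$, we color $S$ by $\phi_K\circ\pi$ and apply Claim~\ref{cl:extend}. As $J$ is a forest, \eqref{eq:agree} now holds for all busy clusters.

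Second, consider a quiet unit. Its rows in $A$ are already colored, and we make its other rows, which are boundary rows, constant. Each of its rows is now rainbow exactly when it is rainbow under $\psi$. Since $\psi$ is proper on this unit, (F1) lets us extend $\theta$ properly to its interior. Doing this for all quiet units completes $\theta$.

Third, a cluster that is not busy has just one attached seed, and this seed is constant under $\theta$. Claim~\ref{cl:repair} gives a repair satisfying~\eqref{eq:agree}. This proves (H2) and completes the proof of Theorem~\ref{thm:packing}.
\end{proof}

\section{Conclusive remarks}\label{sec:conc}

Theorem~\ref{thm:edges} is exact for the orders in Theorem~\ref{thm:regular}. It is natural to ask whether the error term can always be removed.

\begin{problem}
For fixed $k\ge4$, $r\ge1$ and all large $n$, is there a $(k,r)$-graph with $n$ vertices and $\lceil(k-1)(r+1)n/2\rceil$ edges?
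\end{problem}

This would require a new ingredient, since for even $k$ all expansions have even order. Our graphs are also very large, and we do not know the smallest order of a $6$-regular $(4,1)$-graph. Finally, Theorem~\ref{thm:girth} does not cover small values of $r$.

\begin{problem}
Are there $6$-regular $(4,1)$-graphs of arbitrarily large girth?
\end{problem}

\appendix
\section{The fork: Proof of Lemma~\ref{lem:fork}}\label{sec:fork}

Graphs realizing a prescribed set of colorings on given vertices go back to M\"uller~\cite{muller}. We need a bipartite one with control over some degrees. We build it from two standard ingredients: trees whose list sizes equal their degrees~\cite{ERT}, and the layers of Mycielski's construction~\cite{mycielski}.

\begin{claim}\label{cl:tree}
For every $p\in\Z_q^{2q}$ there is a tree $\Theta_p$ with leaves $t_1,\dots,t_{2q}$, pairwise at even distance and with no common neighbors, and with a list $L(v)\subseteq\Z_q$ at each inner vertex $v$, such that the following holds. A coloring of the leaves extends to a proper coloring from these lists if and only if it differs from $p$.
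\end{claim}

\begin{proof}
Take a tree of maximum degree $3$ with $2q$ leaves and color its edges properly with three colors. Prolong it at each leaf by a path with four or five edges, so that the new leaves $t_j$ are pairwise at even distance. Let $x_j',x_j,t_j$ be the last three vertices of the $j$th path. Give its last three edges distinct colors, with color $p_j$ on $x_jt_j$, and complete the proper edge-coloring greedily. Let $L(v)$ be the set of colors of the edges at $v$.

Suppose that the leaves are colored by $p$. In any coloring from the lists, each vertex selects the incident edge that has its color. There are more vertices than edges, so both ends of some edge select it, and they have the same color.

Suppose instead that $t_j$ does not have color $p_j$. Give $x_j$ the color $p_j$, which is not in $L(x'_j)$. Color the other inner vertices greedily, in order of decreasing distance from $x_j'$. Each $v\ne x_j'$ has $|L(v)|=\deg(v)$ and still has an uncolored neighbor when its turn comes. Finally, at most one of the two colors in $L(x'_j)$ is blocked.
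\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fork}]
To join two rows $(x_i)$ and $(y_i)$ by a \emph{crown} is to add all edges $x_iy_j$ with $i\ne j$. If one of the rows is rainbow, then the unique proper extension to the other gives $x_i$ and $y_i$ the same color for all $i$. If it is not rainbow, the other row can be made constant in a missing color.

Take eight disjoint rows $X,Y,Z,Z',T^0,T^1,X^0,X^1$. Join the pairs
$$(X,Y),\quad(Y,Z),\quad(Z,Z'),\quad(T^0,X^0),\quad(T^1,X^1)$$
by crowns. For each coloring $p$ of $T^0\cup T^1$ in which neither row is rainbow, add a copy of $\Theta_p$ with leaves $T^0\cup T^1$. Call an inner vertex $v$ of such a tree odd or even according to its distance from the leaves. For each $j\notin L(v)$, join $v$ to the $j$th vertex of $Z$ if $v$ is odd, and to the $j$th vertex of $Z'$ if $v$ is even. The resulting graph $F^+$ is bipartite: one side consists of $X,Z,T^0,T^1$ and the even vertices. Its input is $X$ and its outputs are $X^0,X^1$. We make two observations.

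\begin{enumerate}[label=(\alph*)]
\item Suppose that $X$ is rainbow. After permuting colors, its $j$th vertex has color $j$, and the same is then forced for $Y$, $Z$ and $Z'$. So the inner vertices are restricted exactly to their lists. By Claim~\ref{cl:tree}, a coloring of $T^0\cup T^1$ extends to the trees if and only if $T^0$ or $T^1$ is rainbow.
\item Suppose that $Y$ is not rainbow. Then every coloring of $T^0\cup T^1$ extends to $Z$, $Z'$ and the trees. Color $Z$ with a color $a$ missing from $Y$, and color $Z'$ with some $b\ne a$. Give the even vertices color $a$ and the odd vertices color $b$, except that an odd vertex adjacent to a leaf of color $b$ takes a third color.
\end{enumerate}

By (a), in every proper coloring of $F^+$,
\begin{equation}\label{eq:or}
\text{if the input is rainbow, then some output is rainbow.}
\end{equation}
Conversely, take any coloring of $X,X^0,X^1$ satisfying~\eqref{eq:or}. Extend it along the crowns to $Y,T^0,T^1$, copying rainbow rows and using constant rows otherwise. Then (a) or (b) completes it. So $F^+$ satisfies (F1).

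Delete edges of $F^+$ one at a time for as long as~\eqref{eq:or} remains true for all proper colorings. Then delete the isolated interior vertices, and call the result $F$. It satisfies (F1), and it satisfies (F2) by minimality.

For (F3), we show that no crown edge at the input or at an output was deleted. Give the $j$th vertex of $X$ color $j$. If an edge between $X$ and $Y$ is missing, its end in $Y$ can take the color of its end in $X$, so $Y$ need not be rainbow. By (b), we can then make $T^0,T^1$ and both outputs constant. If an edge between $T^h$ and $X^h$ is missing, use (a) to make $T^h$ rainbow and $T^{1-h}$ constant. The missing edge allows $X^h$ to be non-rainbow, and $X^{1-h}$ can be constant. Both cases contradict~\eqref{eq:or}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{albertson} M.~O. Albertson, You can't paint yourself into a corner, \emph{J. Combin. Theory Ser. B} 73 (1998), 189--194.

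\bibitem{BS} B. Bollob\'as and N. Sauer, Uniquely colourable graphs with large girth, \emph{Canad. J. Math.} 28 (1976), 1340--1344.

\bibitem{brown} J.~I. Brown, A vertex critical graph without critical edges, \emph{Discrete Math.} 102 (1992), 99--101.

\bibitem{chatterjee} S. Chatterjee, Stein's method for concentration inequalities, \emph{Probab. Theory Related Fields} 138 (2007), 305--321.

\bibitem{erdos} P. Erd\H{o}s, On some aspects of my work with Gabriel Dirac, in: \emph{Graph Theory in Memory of G.~A. Dirac (Sandbjerg, 1985)}, Ann. Discrete Math. 41 (1989), 111--116.

\bibitem{EP} P. Erd\H{o}s and L. P\'osa, On the maximal number of disjoint circuits of a graph, \emph{Publ. Math. Debrecen} 9 (1962), 3--12.

\bibitem{ERT} P. Erd\H{o}s, A.~L. Rubin and H. Taylor, Choosability in graphs, \emph{Congr. Numer.} 26 (1980), 125--157.

\bibitem{ES} P. Erd\H{o}s and H. Sachs, Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl, \emph{Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg Math.-Natur. Reihe} 12 (1963), 251--257.

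\bibitem{ferudun} A. Ferudun, Exact 6-cut rigidity and small-order superconnectivity for the 6-regular case of Dirac's $k=4$ problem, arXiv:2606.18462 (2026).

\bibitem{GJS} M.~R. Garey, D.~S. Johnson and L. Stockmeyer, Some simplified NP-complete graph problems, \emph{Theoret. Comput. Sci.} 1 (1976), 237--267.

\bibitem{GJR} C. Greenhill, S. Janson and A. Ruci\'nski, On the number of perfect matchings in random lifts, \emph{Combin. Probab. Comput.} 19 (2010), 791--817.

\bibitem{HS} A. Hajnal and E. Szemer\'edi, Proof of a conjecture of P. Erd\H{o}s, in: \emph{Combinatorial Theory and its Applications II}, North-Holland (1970), 601--623.

\bibitem{jensen} T.~R. Jensen, Dense critical and vertex-critical graphs, \emph{Discrete Math.} 258 (2002), 63--84.

\bibitem{KY} A. Kostochka and M. Yancey, Ore's conjecture on color-critical graphs is almost true, \emph{J. Combin. Theory Ser. B} 109 (2014), 73--101.

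\bibitem{lattanzio} J.~J. Lattanzio, A note on a conjecture of Dirac, \emph{Discrete Math.} 258 (2002), 323--330.

\bibitem{MS} A. Martinsson and R. Steiner, Vertex-critical graphs far from edge-criticality, \emph{Combin. Probab. Comput.} 34 (2025), 151--157.

\bibitem{molloy} M. Molloy, The list chromatic number of graphs with small clique number, \emph{J. Combin. Theory Ser. B} 134 (2019), 264--284.

\bibitem{muller} V. M\"uller, On colorings of graphs without short cycles, \emph{Discrete Math.} 26 (1979), 165--176.

\bibitem{mycielski} J. Mycielski, Sur le coloriage des graphes, \emph{Colloq. Math.} 3 (1955), 161--162.

\bibitem{PY} C.~H. Papadimitriou and M. Yannakakis, Optimization, approximation, and complexity classes, \emph{J. Comput. System Sci.} 43 (1991), 425--440.

\bibitem{SS} E. Skottova and R. Steiner, Critical edge sets in vertex-critical graphs, arXiv:2508.08703 (2025).

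\end{thebibliography}

\end{document}
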